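\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sg}{\mathbf{s}}
\newcommand{\Hm}{\mathcal{H}^{m}}
\begin{document}

\title{On minimizers of a free boundary problem\\ and singular minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension, each minimizer of the free boundary Allen--Cahn energy with parameter $\eps$ lies within $C\eps$, locally in $L^1$, of an area minimizing boundary. Conversely, each area minimizing boundary lies within $C\eps$ of a minimizer. The rate is optimal, $C$ depends only on the dimension, and nothing is assumed about the singularities. The same holds for the classical Allen--Cahn energy with rate $\eps|\log\eps|$. As an application, every global minimizer in $\R^8$ has a unique asymptotic cone.
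\end{abstract}

\section{Introduction}

This paper concerns the free boundary problem
\begin{equation}\label{FB}
\Delta u=0\ \text{ in }\Omega:=\{-1<u<1\},\qquad |\nabla u|=1\ \text{ on }\partial\Omega .
\end{equation}
It is the Euler--Lagrange equation, for $\alpha=0$ and $\eps=1$, of
\[
J_\eps(u;B):=\int_B\Big[\eps|\nabla u|^2+\frac{W(u)}{\eps}\Big],\qquad W(u)=(1-u^2)^\alpha\chi_{(-1,1)}(u).
\]
We allow any $\alpha\in[0,2]$, so that $\alpha=2$ is the Allen--Cahn energy. The functions $u$ take values in $[-1,1]$, and minimality is understood with respect to compactly supported perturbations.

In the plane, Traizet \cite{T} found an exact correspondence between free boundary problems of this type and minimal surfaces. No such formula is known in higher dimensions, and the relation has been studied from two sides.

On one side, solutions have been built from particular minimal surfaces. Kamburov \cite{K} used the Bombieri--De Giorgi--Giusti graph. Liu, Wang and Wei \cite{LWW} used catenoids and the foliation around Simons' cone, and obtained a nontrivial global minimizer for (\ref{FB}) in $\R^8$. For $\alpha=2$ see \cite{DKW,PW}, and the recent uniqueness theorem of Lee and Sarnataro \cite{LS} for Simons' cone. These constructions start from a smooth surface whose Jacobi operator is well understood.

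On the other side, minimizers of $J_\eps$ subconverge to area minimizing boundaries as $\eps\to0$, by Modica \cite{Mo} and Caffarelli--C\'ordoba \cite{CC}. This is a compactness statement and gives no rate. Near smooth points of the limit, quantitative estimates come from Savin \cite{Sa}, Valdinoci \cite{V} and Wang--Wei \cite{WW}. For $n\le7$ all points are smooth. In this range even stable solutions are now known to be one dimensional when $\alpha=2$ \cite{OA}; see \cite{CFFS} for (\ref{FB}) in $\R^3$. Nontrivial global minimizers occur for $n\geq 8$, and their limits are singular. To our knowledge, no rate was available for general singular limits.

Our aim is a quantitative correspondence, in both directions, which covers all minimizers in all dimensions. For a set $M$ let $\sg_M:=\chi_M-\chi_{M^c}$, and for $0<\eps\le\frac12$ put
\[
\ell:=\eps\quad\text{if }\alpha<2,\qquad\qquad \ell:=\eps|\log\eps|\quad\text{if }\alpha=2 .
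\]

\begin{theorem}\label{main}
Let $n\ge2$ and let $u$ minimize $J_\eps$ in $B_{10}\subset\R^n$. Then there is a set $M$ which minimizes perimeter in $B_1$ and satisfies
\begin{equation}\label{rate}
\int_{B_1}|u-\sg_M|\le C(n,\alpha)\,\ell .
\end{equation}
\end{theorem}

The one dimensional solution has $\int_{B_1}(1-|u|)\ge c\eps$. Hence (\ref{rate}) is optimal for every $\alpha<2$, and in particular for (\ref{FB}). The converse holds with the same rate.

\begin{theorem}\label{converse}
Let $n\geq2$ and let $M$ minimize perimeter in $B_{10}\subset\R^n$. For each $\eps\in(0,\frac12]$ there is a minimizer $u$ of $J_\eps$ in $B_1$ which satisfies (\ref{rate}).
\end{theorem}

The singular set of $\partial M$ is arbitrary here. Its tangent cones need not be unique, strictly stable or strictly minimizing. Rescaling Theorem \ref{main} gives a substitute for Savin's theorem which remains true above the critical dimension. At every scale, the interface of a global minimizer for (\ref{FB}) is at bounded mean distance from an area minimizing hypersurface.

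\begin{corollary}\label{entire}
Let $u$ minimize $J_1$ in $\R^n$. For each $R\ge2$ there is a perimeter minimizer $M$ in $B_R$ such that $\int_{B_R}|u-\sg_M|$ is at most $CR^{n-1}$ if $\alpha<2$, and at most $CR^{n-1}\log R$ if $\alpha=2$.
\end{corollary}

The relative errors are summable over dyadic scales, so asymptotic results for minimal surfaces can be carried over. We give one instance. A \emph{blow-down} of $u$ is an $L^1_{loc}$ limit of $R_j^{-1}\{u>0\}$ with $R_j\to\infty$.

\begin{theorem}\label{unique}
Let $n\ge3$ and let $u$ minimize $J_1$ in $\R^n$. If one blow-down of $u$ has smooth boundary away from the origin, then it is the only blow-down. In particular, every global minimizer in $\R^8$ has a unique blow-down.
\end{theorem}

These results fall short of an exact correspondence between entire objects. The set in Corollary \ref{entire} depends on $R$, and we do not decide whether every minimizing cone is the blow-down of a global minimizer. Nor do we remove the logarithm when $\alpha=2$.

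\medskip

Let us describe the proofs. To locate a surface within $\ell$, energies must be compared within $\ell^2$. The first observation is that the outer parallel sets of a minimizer are unions of its translates, and therefore minimize perimeter from the inside. A transition layer placed entirely on the outer side is then a variational barrier for $J_\eps$, whatever the singularities are. This barrier and a penalized Plateau problem produce a set within $C\ell$ of $u$ which minimizes perimeter up to a volume term of size $\ell$. The second step removes that term. It rests on a Harnack inequality for the volume between two ordered almost minimizers, proved by induction on scales.

Several of the tools are borrowed. Profiles of a distance function were used as pointwise barriers in \cite{ESS,NV}. The quadratic cost of local translations, combined with maxima and minima, is a device from \cite{CSV}. The penalizations are in the spirit of \cite{CL}. The use of the Bombieri--Giusti inequality \cite{BG} on Jacobi fields goes back to Simon \cite{Si2}; see also \cite{Wa}. Theorem \ref{unique} follows Simon's scheme \cite{Si1}.

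\section{Barriers from minimizing sets}

In Sections 2--5, constants depend only on $n$ and $\alpha$, except within compactness arguments. We assume that $\eps$ is small, since otherwise Theorems \ref{main} and \ref{converse} are trivial. We write $m=n-1$, $N_s(A)=\{\dist(\cdot,A)<s\}$, and $P$ for perimeter. We often use
\begin{equation}\label{sub}
P(A\cup A')+P(A\cap A')\le P(A)+P(A')
\end{equation}
and
\begin{equation}\label{lat}
J_\eps(\max\{v,w\})+J_\eps(\min\{v,w\})=J_\eps(v)+J_\eps(w).
\end{equation}

\subsection{Preliminaries on minimizers}

A set $F$ is a \emph{$\Lambda$-minimizer} in an open set $O$ if
\[
P(F;O')\le P(A;O')+\Lambda|F\triangle A|\qquad\text{whenever }F\triangle A\Subset O'\Subset O .
\]
We recall the standard theory \cite{Ma}. Such a set has an open representative, which we always use. It satisfies volume and perimeter density estimates. Outside a closed singular set of dimension at most $n-8$, its boundary is a $C^{1,\gamma}$ hypersurface with weak mean curvature bounded by $\Lambda$. If $\Lambda_j\to0$, any sequence of $\Lambda_j$-minimizers subconverges in $L^1_{loc}$ to a minimizer. The perimeter measures then converge weakly. The boundaries converge locally in Hausdorff distance, and as single $C^1$ graphs near regular points of the limit.

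Let $g$ be the odd nondecreasing solution of $g'=\sqrt{W(g)}$, and let $\Phi'=2\sqrt W$. We define a length $L\simeq\ell$ and a number $\tau\geq 0$ as follows.
\begin{itemize}
\item If $\alpha<2$, then $g$ first reaches $1$ at a finite time $T$. Put $L=T\eps$ and $\tau=0$.
\item If $\alpha=2$, then $g=\tanh$. Put $L=2\ell$ and $\tau=1-g(L/\eps)\simeq\eps^4$.
\end{itemize}
The next lemma collects known facts.

\begin{lemma}\label{known}
Let $u$ minimize $J_\eps$ in $B_{10}$, and let $C\eps\le r\le\frac14$. Then:
\begin{enumerate}
\item[(a)] $J_\eps(u;B_9)\le C$ and $|N_r(\{u=0\})\cap B_8|\le Cr$.
\item[(b)] If $x\in B_8$ and $u(x)=0$, then each of $B_r(x)\cap\{u>0\}$ and $B_r(x)\cap\{u<0\}$ contains a ball of radius $cr$.
\item[(c)] $|u|\ge1-2\tau$ in $B_8\setminus N_{C\ell}(\{u=0\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following estimates from \cite{CC} (see also \cite{PV} for $\alpha=0$). The function $u$ is continuous, and $J_\eps(u;B_r(x))\le Cr^m$. If $|u(x)|\le\theta<1$ and $r\ge C_\theta\eps$, then both $\{u>\frac12\}$ and $\{u<-\frac12\}$ have measure at least $c_\theta r^n$ in $B_r(x)$.

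By the relative isoperimetric inequality, a ball of radius $s\ge C\eps$ centered at a zero carries energy at least $cs^m$. A covering argument gives $|N_s(\{u=0\})\cap B_r(x)|\le Csr^m$ for $s\le r$. This yields (a), and also (b) on taking $s=cr$.

For (c), we know that $|u|>\theta$ at distance more than $C_\theta\eps$ from the zeros. Suppose $u>\theta$ there, put $f=1-u$, and rescale to $\eps=1$. If $\alpha=2$, then $\Delta f\ge f$, so $f$ decays exponentially with the distance, and (c) follows. If $\alpha<2$, then $f$ is subharmonic, because lowering $f$ does not raise $W$. Comparison with a cutoff of $f$, together with Caccioppoli's inequality, gives
\[
\int_{B_\rho\cap\{f>0\}}f^\alpha\le Ch^{-2}\int_{B_{\rho+h}}f^2 .
\]
By the mean value inequality, $I(\rho)=\int_{B_\rho}f^2$ satisfies $I(\rho)\le Ch^{-C}I(\rho+h)^{2-\alpha/2}$. If $\theta$ is close to $1$, iteration gives $I(1)=0$.
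\end{proof}

The same covering argument proves the analogue of (b) for a perimeter minimizer and its complement, at all small scales.

\subsection{Analysis of the barrier}

For a bounded open set $F$ define
\[
w_F(x):=\max\Big\{g\Big(\frac{L-\dist(x,F)}{\eps}\Big)-\tau,\,-1\Big\}.
\]
Thus $w_F=1-2\tau$ on $F$, and $w_F=-1$ outside $N_{2L}(F)$.

\begin{lemma}\label{barrier}
Let $F$ be an open set of finite perimeter, and let $B$ be a ball with $N_{2L}(F)\Subset B\subset B_{10}$. Suppose that $D\subset F$ and $\lambda\ge0$ satisfy
\begin{equation}\label{inner}
P(F)+\lambda|F\setminus A|\le P(A)\qquad\text{whenever }D\subset A\subset F.
\end{equation}
If $v\in H^1(B;[-1,1])$ and $v\ge1-2\tau$ on $N_{2L}(D)$, then
\[
J_\eps(\max\{v,w_F\};B)+\lambda\int_B\big(\Phi(w_F)-\Phi(v)\big)_+\le J_\eps(v;B)+C\tau^2/\eps .
\]
\end{lemma}

\begin{proof}
Write $w=w_F$ and fix $t\in(-1,1-2\tau)$. Then $\{w>t\}=N_s(F)$ for some $s\in(0,2L)$. The set $A_0:=\{\min\{v,w\}>t\}$ contains $D+z$ for all $|z|<s$, and it has finite perimeter for almost every $t$. Choose a dense sequence $z_i$ in $B_s$ and put $A_i=A_{i-1}\cup(F+z_i)$. By (\ref{sub}) and a translate of (\ref{inner}),
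\begin{align*}
P(A_i)&\le P(A_{i-1})+P(F+z_i)-P\big(A_{i-1}\cap(F+z_i)\big)\\
&\le P(A_{i-1})-\lambda|A_i\setminus A_{i-1}| .
\end{align*}
Since $F$ is open, the sets $A_i$ increase to $N_s(F)$. Summing and using lower semicontinuity, we get
\[
P(\{w>t\})+\lambda\,|\{w>t\ge v\}|\le P(\{\min\{v,w\}>t\}).
\]
Multiply by $\Phi'(t)$ and integrate. The coarea formula gives
\begin{equation}\label{co}
\int|\nabla\Phi(w)|+\lambda\int(\Phi(w)-\Phi(v))_+\le\int|\nabla\Phi(\min\{v,w\})|\le J_\eps(\min\{v,w\}).
\end{equation}
On the other hand,
\[
J_\eps(w)-\int|\nabla\Phi(w)|=\frac1\eps\int\Big(\eps|\nabla w|-\sqrt{W(w)}\Big)^2\le C\tau^2/\eps .
\]
Indeed, the integrand vanishes if $\alpha<2$, while $\sqrt W$ is Lipschitz if $\alpha=2$. The lemma follows from (\ref{co}) and (\ref{lat}).
\end{proof}

To apply this to a minimizer, we first enlarge its positive phase, at a cost of order $\ell^2$.

\begin{lemma}\label{thick}
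Let $u$ minimize $J_\eps$ in $B_{10}$. There is a function $U$, equal to $u$ outside $B_8$, such that $J_\eps(U;B_9)\le J_\eps(u;B_9)+C\ell^2$ and
\[
U\ge1-2\tau\ \text{ on }B_5\cap N_{2L}(\{u\ge-\tfrac12\}),\qquad U\le0\ \text{ on }B_5\setminus N_{C\ell}(\{u>0\}).
\]
\end{lemma}

\begin{proof}
Fix $\eta\in C_c^\infty(B_7)$ with $\eta=1$ on $B_6$. For small $z\in\R^n$ put $\Psi_z(x)=x-\eta(x)z$ and $u_z=u\circ\Psi_z^{-1}$. Then $u_z(x)=u(x+z)$ in $B_5$. After a change of variables, $z\mapsto J_\eps(u_z;B_9)$ is smooth, with second derivatives bounded by $CJ_\eps(u;B_9)\le C$. It has a minimum at $z=0$, so
\[
J_\eps(u_z)-J_\eps(u)\le C|z|^2 .
\]

Let $r=K\ell$ with $K$ a large constant, and let $x\in B_5\cap N_{2L}(\{u\ge-\frac12\})$. By Lemma \ref{known}(c), $B_r(x)$ meets $\{u\ge0\}$. So either $u>0$ on $B_r(x)$, or $u$ has a zero there. In both cases, by (b) and (c), $B_{2r}(x)$ contains a ball of radius $cr/2$ on which $u\ge1-2\tau$.

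Take a $cr/4$-net $z_1,\dots,z_k$ of $B_{2r}$ with $k\le C$, and set $U=\max_i u_{z_i}$. The two pointwise bounds follow. By (\ref{lat}) and the minimality of $u$, the excess $J_\eps(\cdot)-J_\eps(u)$ of a maximum of competitors is at most the sum of their excesses. This gives the energy bound.
\end{proof}

\begin{proposition}\label{almost}
Let $u$ minimize $J_\eps$ in $B_{10}$. There is an $\ell$-minimizer $G$ in $B_3$ such that $\int_{B_3}|u-\sg_G|\le C\ell$.
\end{proposition}

\begin{proof}
Choose $|t|<\frac12$ such that $E=\{u>t\}$ has finite perimeter in $B_9$ and $|\{u=t\}|=0$. Let $G$ minimize
\[
P(G;B_4)+\ell\,|G\triangle E|
\]
among the sets which agree with $E$ outside $B_3$. Then $G$ is an $\ell$-minimizer in $B_3$.

Let $F$ be an open representative of $G\cap B_4$, and let $D=F\cap E$. If $D\subset A\subset F$, then $F\setminus A\subset B_3\setminus E$ up to a null set. Comparing $G$ with $G\setminus(F\setminus A)$ gives (\ref{inner}) with $\lambda=\ell$. Apply Lemma \ref{barrier} in $B_9$ with $v=U$. Since $\max\{U,w_F\}$ is a competitor for $u$,
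\[
\ell\int(\Phi(w_F)-\Phi(U))_+\le J_\eps(U)-J_\eps(u)+C\tau^2/\eps\le C\ell^2 .
\]
The integrand is at least $c$ on $F\setminus N_{C\ell}(\{u>0\})$. With Lemma \ref{known}(a), this gives $|F\cap\{u\le0\}|\le C\ell$. The same argument for $-u$ and $G^c$ gives $|B_3\cap G^c\cap\{u\ge0\}|\le C\ell$. Finally, $\int_{B_3}(1-|u|)\le C\ell$ by Lemma \ref{known}(a) and (c).
\end{proof}

\section{The gap between ordered almost minimizers}

\subsection{A Harnack inequality for the volume}

We need three facts about a perimeter minimizer $M$ in a ball. Let $\Gamma$ be a connected component of the regular part of $\partial M$.
\begin{enumerate}
\item[(i)] $\Gamma$ is stationary in the whole ball, as one sees by cutting off the singular set. Hence it obeys the monotonicity formula, and it is not relatively compact in the ball.
\item[(ii)] If $M'$ is another minimizer and $\Hm(\Gamma\cap\partial M')>0$, then $\Gamma\subset\partial M'$. This follows from analyticity, since the singular set of $\partial M'$ does not disconnect $\Gamma$. If $M$ and $M'$ are ordered, the points of $\Gamma$ are also regular for $\partial M'$, because its tangent cones there lie in a half space.
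\item[(iii)] A nonnegative continuous superharmonic function on the regular part is locally integrable on $\partial M$, also near singular points. This follows from the weak Harnack inequality of Bombieri and Giusti \cite{BG}, which bounds the mean of a nonnegative supersolution on a small ball by a multiple of its infimum. It applies to the truncations of the function, since the singular set has zero capacity.
\end{enumerate}

\begin{proposition}\label{harnack}
There is $C_0=C_0(n)$ with the following property. If $F\subset F'$ are $\Lambda$-minimizers in $B_2$, $0<\Lambda\le1$, and $Z=(F'\setminus F)\cap B_2$, then
\[
|Z\cap B_1|\le C_0\big(|Z\setminus B_1|+\Lambda\big).
\]
\end{proposition}

\begin{proof}
Let $\mu$ be the sum of the perimeter measures of $F$ and $F'$, and let $h=\dist(\cdot,\partial F)+\dist(\cdot,\partial F')$. Let $4\vartheta$ be the area of an $m$-dimensional disc of radius $\frac12$. For $x\in\partial F$ with $B_{2r}(x)\subset B_2$, we measure the typical width of the gap by
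\[
a(x,r):=\Lambda r^2+\inf\big\{t\ge0:\ \mu(\{h>t\}\cap B_{2r}(x))\le\vartheta r^m\big\}.
\]

\emph{Step 1.} We claim that there is $C_1=C_1(n)$ such that, for each such ball, one can find a finite (possibly empty) family of balls $B_\rho(x_i)$, with $x_i\in\partial F$ and $B_{2\rho}(x_i)\subset B_{2r}(x)$, satisfying
\begin{gather}
\Big|Z\cap B_r(x)\setminus\bigcup_iB_\rho(x_i)\Big|\le C_1r^ma(x,r),\label{s1}\\
\sum_i\rho^ma(x_i,\rho)\le\tfrac12r^ma(x,r),\qquad\sum_i\rho^m\le\tfrac12r^m.\label{s2}
\end{gather}

By scaling we take $x=0$ and $r=1$. Suppose that the claim fails with $C_1=j$ for $\Lambda_j$-minimizers $F_j\subset F_j'$, and write $a_j=a_j(0,1)>0$. Since the empty family fails, $a_j\to0$. In particular $\Lambda_j\to0$. Along a subsequence the two sets converge to minimizers $M\subset M'$ in $B_2$, with $0\in\partial M$.

Let $\Gamma$ be a component of the regular part of $\partial M$ which meets $B_{3/2}$. By (i), $\Hm(\Gamma)\ge4\vartheta$. As $h_j\le a_j$ outside a set of $\mu_j$-measure at most $\vartheta$, we have $\Hm(\Gamma\cap\partial M')>0$. Hence $\Gamma\subset\partial M'$ by (ii). The same holds with $M$ and $M'$ exchanged. So the boundaries agree in $B_{3/2}$, and since the sets are ordered, $M=M'$ there.

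Near each point of $\Gamma$, the boundaries $\partial F_j$ and $\partial F_j'$ are ordered graphs converging in $C^1$. Their difference solves a linear uniformly elliptic equation in divergence form, with right hand side bounded by $2\Lambda_j\le2a_j$. On a fixed compact subset of $\Gamma$ of area greater than $2\vartheta$, the difference is $O(a_j)$ at some point. By Harnack's inequality it is $O(a_j)$ on every compact subset of $\Gamma$.

By interior estimates, along a subsequence $h_j/a_j$ converges locally uniformly, on both graphs, to a function $w\ge0$ with $\big|\Delta_\Gamma w+|A_\Gamma|^2w\big|\le2$ weakly. Here $A_\Gamma$ is the second fundamental form. We do this for all such $\Gamma$. Since $\Delta_\Gamma|x|^2=2m$, the function $w+(4-|x|^2)/m$ is nonnegative and superharmonic. By (iii), $w$ is locally integrable on $\partial M\cap B_{3/2}$.

Let $S$ be the singular set of $\partial M$ in $\overline{B}_1$. For small $\rho$, take a maximal $\rho/2$-separated set $\{y_i\}\subset S$, and points $x_{ij}\in\partial F_j$ with $x_{ij}\to y_i$. The measures $\mu_j$ do not concentrate on the singular set. Chebyshev's inequality therefore gives
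\[
\limsup_{j\to\infty}\frac{a_j(x_{ij},\rho)}{a_j}\le\rho^2+C\rho^{-m}\int_{\partial M\cap B_{3\rho}(y_i)}w .
\]
The balls $B_{3\rho}(y_i)$ have bounded overlap, and each contains area at least $c\rho^m$. Thus
\[
\limsup_{j\to\infty}\sum_i\rho^m\Big(1+\frac{a_j(x_{ij},\rho)}{a_j}\Big)\le C\int_{\partial M\cap N_{3\rho}(S)}(1+w).
\]
Fix $\rho$ so small that the right hand side is less than $\frac12$. Then (\ref{s2}) holds for large $j$. The part of $Z_j\cap B_1$ outside the balls $B_\rho(x_{ij})$ lies between the two graphs over a fixed compact subset of the regular part. Its volume is $O(a_j)$. So (\ref{s1}) holds with a constant independent of $j$, a contradiction.

\emph{Step 2.} Apply Step 1 to each new ball, and repeat. By (\ref{s2}), the total volume of the balls of the $k$-th generation tends to zero, and the terms coming from (\ref{s1}) are dominated by a geometric series. Hence
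\begin{equation}\label{local}
|Z\cap B_r(x)|\le2C_1r^ma(x,r).
\end{equation}

\emph{Step 3.} Suppose that the proposition fails. Then there are pairs with $|Z_j\cap B_1|>jV_j$, where $V_j=|Z_j\setminus B_1|+\Lambda_j$. Since $V_j\to0$, their limits $M\subset M'$ agree in $B_2\setminus\overline B_1$. By (i), every component of either regular part meets this annulus. By (ii), $M=M'$ in $B_2$.

Over a small piece of each component inside the annulus, the two graphs enclose a volume at most $V_j$. Harnack's inequality shows as before that $h_j=O(V_j)$ over every compact subset of the regular part. Cover $\partial M\cap\overline B_1$ by finitely many balls $B_{1/8}(y_i)$ centered on it, and choose $x_{ij}\in\partial F_j$ with $x_{ij}\to y_i$. Then $a_j(x_{ij},\frac14)=O(V_j)$, and the balls $B_{1/4}(x_{ij})$ cover $Z_j\cap B_1$ for large $j$. Now (\ref{local}) gives $|Z_j\cap B_1|=O(V_j)$, a contradiction.
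\end{proof}

\subsection{Competitors with small excess}

The next estimate converts an error $\Lambda^2$ in area into an error $\Lambda$ in volume. For inequalities of this quadratic type on smooth surfaces and on certain Lawson cones, see \cite{DM}.

\begin{lemma}\label{stab}
There are $K,C,\Lambda_0>0$, depending only on $n$, with the following property. Let $G$ be a $\Lambda$-minimizer in $B_3$, with $0<\Lambda\le\Lambda_0$. If $A\supset G$ and $A\setminus G\subset B_2$, then
\[
\Lambda|(A\setminus G)\cap B_1|\le P(A;B_{5/2})-P(G;B_{5/2})+K\Lambda|(A\setminus G)\setminus B_1|+C\Lambda^2 .
\]
\end{lemma}

\begin{proof}
Put $K=4C_0+1$ and $\Lambda_0=1/K$. All perimeters are taken in $B_{5/2}$. Among the sets $A$ in the statement, let $A_*$ minimize
\[
I(A)=P(A)-P(G)-\Lambda|(A\setminus G)\cap B_1|+K\Lambda|(A\setminus G)\setminus B_1| .
\]
Let $A$ be any set with $A\triangle A_*\Subset B_2$. By (\ref{sub}), $P(A\cup G)\le P(A)+\Lambda|G\setminus A|$. Comparing $A_*$ with $A\cup G$, we find that $A_*$ is a $K\Lambda$-minimizer in $B_2$.

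Let $X$ and $Y$ be the volumes of $A_*\setminus G$ inside and outside $B_1$. Since $P(A_*)-P(G)\ge-\Lambda(X+Y)$,
\[
0=I(G)\ge I(A_*)\ge-2\Lambda X+4C_0\Lambda Y .
\]
Thus $C_0Y\le X/2$. Proposition \ref{harnack} gives $X\le C_0(Y+K\Lambda)$, so $X\le2C_0K\Lambda$. Consequently $I(A)\ge I(A_*)\ge-4C_0K\Lambda^2$ for every admissible $A$.
\end{proof}

\section{From minimizers to minimal surfaces---Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ be given by Proposition \ref{almost}. Let $M$ minimize $P(\cdot\,;B_{5/2})$ among the sets which agree with $G$ outside $B_1$. Then $P(M\cap G)\ge P(M)$, and so $P(M\cup G)\le P(G)$ by (\ref{sub}). Lemma \ref{stab}, with $\Lambda=\ell$ and $A=M\cup G$, gives $|M\setminus G|\le C\ell$. Passing to complements gives $|G\setminus M|\le C\ell$. Together with Proposition \ref{almost}, this proves (\ref{rate}).
\end{proof}

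Corollary \ref{entire} follows, since $u(R\,\cdot)$ minimizes $J_{1/R}$.

\section{From minimal surfaces to minimizers---Proof of Theorem \ref{converse}}

After a dilation, we may assume that $M$ minimizes perimeter in $B_5$, and look for a minimizer of $J_\eps$ in $B_{1/2}$. We build one barrier on each side of $\partial M$. For $d\in(4L,5L)$ put
\[
D=\{x\in B_{5/4}\setminus\overline B_1:\dist(x,M^c)>d\},\qquad O=B_{1-4L}\cup(M\cap B_1).
\]
Define $D'$ and $O'$ in the same way, with the exterior of $M$ in place of $M$. Choose $d$ so that $D$ and $D'$ have finite perimeter.

Let $F$ minimize $P(F)+\ell^2|F|$ under the constraint $D\subset F\subset D\cup O$. It is an $\ell^2$-minimizer in the open set $O$, so we may take it open. It satisfies (\ref{inner}) with $\lambda=\ell^2$. Define $F'$ likewise. By construction,
\begin{equation}\label{apart}
\dist(F,D')\ge4L,\qquad\dist(F',D)\ge4L .
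\end{equation}

\begin{lemma}\label{fill}
We have $|(M\setminus F)\cap B_1|+|(M^c\setminus F')\cap B_1|\le C\ell$.
\end{lemma}

\begin{proof}
We repeat the proof of Lemma \ref{thick} for the perimeter. Use a cutoff $\eta\in C_c^\infty(B_2)$ equal to $1$ on $B_{3/2}$, and (\ref{sub}) in place of (\ref{lat}). For a net $\{z_i\}$ as in that proof, the set $M^\flat=M\cap\bigcap_i\Psi_{z_i}(M)$ agrees with $M$ outside $B_2$ and satisfies
\[
P(M^\flat;B_{5/2})\le P(M;B_{5/2})+C\ell^2,\qquad|M\setminus M^\flat|\le C\ell .
\]
If $x\in B_{5/4}$ and $\dist(x,M^c)\le d$, then $x+z_i\notin M$ for some $i$. Hence $M^\flat\cap(B_{5/4}\setminus\overline B_1)\subset D$.

It follows that $F\cup(M^\flat\cap B_{5/4})$ is a competitor for $F$. By (\ref{sub}),
\[
P(F\cap M^\flat;B_{5/4})\le P(M^\flat;B_{5/4})+C\ell^2 .
\]
Therefore $\widetilde F=M^\flat\setminus(B_1\setminus F)$ satisfies $P(\widetilde F;B_{5/2})\le P(M;B_{5/2})+C\ell^2$. Also $|(M\setminus\widetilde F)\setminus B_1|\le C\ell$. Lemma \ref{stab}, with $G=M^c$, $A=\widetilde F^c$ and $\Lambda=\ell$, gives $|(M\setminus\widetilde F)\cap B_1|\le C\ell$. This bounds the first term, and the second is symmetric.
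\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Let $u$ minimize $J_\eps(\cdot\,;B_2)$ in $H^1(B_2;[-1,1])$ under the constraints
\[
u\ge1-2\tau\ \text{ on }N_{2L}(D),\qquad u\le-1+2\tau\ \text{ on }N_{2L}(D').
\]
These two sets are at positive distance and $W$ is lower semicontinuous, so $u$ exists. Neither set meets $B_{1/2}$, so $u$ is an unconstrained minimizer there.

By (\ref{apart}), $w_F=-1$ on $N_{2L}(D')$. Hence $\max\{u,w_F\}$ is admissible, and Lemma \ref{barrier} yields
\[
\ell^2\int_F\big(\Phi(1-2\tau)-\Phi(u)\big)_+\le C\tau^2/\eps .
\]
If $\alpha<2$, this says that $u=1$ on $F$. If $\alpha=2$, we use $\Phi(b)-\Phi(a)\ge c(b-a)^2$ for $a<b$ and get $\int_F(1-u)\le C\eps^2$. In the same way $\int_{F'}(1+u)\le C\eps^2$. Lemma \ref{fill} now gives $\int_{B_1}|u-\sg_M|\le C\ell$.
\end{proof}

\section{Uniqueness of the asymptotic cone---Proof of Theorem \ref{unique}}

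Let $E_k=2^{-k}\{u>0\}$. By Corollary \ref{entire} there are perimeter minimizers $M_k$ in $B_{32}$ with
\begin{equation}\label{Mk}
|(M_k\triangle E_k)\cap B_{32}|\le C2^{-k/2}.
\end{equation}
Fix a smooth nonincreasing function $\varphi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
\[
\Theta(M,r)=r^{-m}\int_{\partial M}\varphi(|x|/r),\qquad\theta_k=\Theta(M_k,1),\qquad D_k=\int_{\partial M_k\cap(B_8\setminus B_{1/8})}(x\cdot\nu)^2 .
\]

Two minimizers satisfy $|P(M;B_t)-P(M';B_t)|\le\Hm((M\triangle M')\cap\partial B_t)$ for almost every $t$. Integrating this and using (\ref{Mk}), we get
\[
\Theta(M_k,2^i)=\theta_{k+i}+O(2^{-k/2})\qquad\text{for }|i|\le4 .
\]
The monotonicity formula for $M_k$ then gives
\[
\theta_{k+1}\ge\theta_k-C2^{-k/2},\qquad D_k\le C(\theta_{k+4}-\theta_{k-4})+C2^{-k/2}.
\]
The sequence $\theta_k$ is bounded, so it has a limit $\theta_\infty$, and $D_k\to0$. In particular all blow-downs are minimizing cones.

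For a large constant $b$, the sequence $e_k=\theta_\infty-\theta_k+b2^{-k/2}$ decreases to zero, and
\begin{equation}\label{sk}
s_k^2:=e_{k-4}-e_{k+4}\ge c\,(D_k+2^{-k/2}).
\end{equation}
Let $\mathcal A=B_4\setminus B_{1/8}$. Integration along rays gives $|(M_k\triangle\frac12M_k)\cap\mathcal A|\le C\sqrt{D_k}$. Therefore
\begin{equation}\label{step}
|(E_k\triangle E_{k+1})\cap\mathcal A|\le Cs_k .
\end{equation}

If some blow-down is $\emptyset$ or $\R^n$, then $u$ has no zeros by the density estimates, and there is nothing to prove. Otherwise, let $\mathcal C$ be a blow-down with smooth link $\Sigma$. Constants may now depend on $\mathcal C$. Put $d_k=|(E_k\triangle\mathcal C)\cap\mathcal A|$. As $\mathcal C$ is a cone, $\liminf d_k=0$ and $\theta_\infty=\Theta(\mathcal C,1)$.

\begin{lemma}\label{loj}
There are $\delta>0$ and $\gamma\in(0,\frac12)$ such that, if $k$ is large and $d_k\le\delta$, then $e_{k-4}^{1-\gamma}\le Cs_k$.
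\end{lemma}

\begin{proof}
For $\delta$ small and $k$ large, $\partial M_k$ is a smooth graph over $\partial\mathcal C$ in $B_2\setminus B_{1/4}$, small in $C^4$. The function $x\cdot\nu$ is a Jacobi field on it, so its $C^2$ norm on $B_1\setminus B_{1/2}$ is at most $C\sqrt{D_k}$. For $t\in[\frac12,1]$ let $\Sigma_t=t^{-1}(\partial M_k\cap\partial B_t)$. The minimal surface equation in polar coordinates shows that the mean curvature $H_{\Sigma_t}$ of $\Sigma_t$ in the sphere is $O(\sqrt{D_k})$.

Simon's inequality \cite[Theorem 3]{Si1} provides $\gamma\in(0,\frac12)$ such that every hypersurface $\Sigma'$ of the sphere which is close to $\Sigma$ in $C^3$ satisfies
\[
\big|\,|\Sigma'|-|\Sigma|\,\big|^{1-\gamma}\le C\|H_{\Sigma'}\|_{L^2}.
\]
By the divergence theorem,
\[
m\,t^{-m}P(M_k;B_t)=\int_{\Sigma_t}\sqrt{1-(x\cdot\nu)^2}=|\Sigma_t|+O(D_k).
\]
Integrating in $t$ gives $|\theta_k-\theta_\infty|^{1-\gamma}\le C\sqrt{D_k}$. Since $e_{k-4}\le e_k+s_k^2$ and $1-\gamma>\frac12$, the lemma follows from (\ref{sk}).
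\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
For large $k$ with $d_k\le\delta$, Lemma \ref{loj} and concavity give
\[
s_k\le Cs_k^2\,e_{k-4}^{\gamma-1}\le C\big(e_{k-4}^\gamma-e_{k+4}^\gamma\big).
\]
Start at a large index $k_0$ for which $d_{k_0}<\delta/2$. By (\ref{step}) and induction,
\[
d_k\le d_{k_0}+Ce_{k_0-4}^\gamma<\delta\qquad\text{for all }k\ge k_0 .
\]
Letting $k_0\to\infty$ along a sequence with $d_{k_0}\to0$, we conclude that $d_k\to0$. Since $\mathcal C$ is a cone, $R^{-1}\{u>0\}\to\mathcal C$ in $L^1_{loc}(\R^n)$ as $R\to\infty$.

In $\R^8$ the singular set of a minimizing cone has dimension zero, so it contains no ray. Every blow-down is therefore smooth away from the origin, and the last assertion follows.
\end{proof}

\end{document}
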